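\documentclass{scrartcl}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\theoremstyle{plain}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem{Condition}{Condition}
\renewcommand{\theCondition}{C\arabic{Condition}}
\theoremstyle{definition}
\newtheorem{Definition}[Theorem]{Definition}
\newtheorem{Notation}[Theorem]{Notation}
\newtheorem{Remark}[Theorem]{Remark}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\1}{\mathbf{1}}
\newcommand{\Co}{\mathcal{C}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\eps}{\varepsilon}
\newcommand{\norm}[1]{\left\lVert #1 \right\rVert}
\newcommand{\abs}[1]{\left| #1 \right|}

\title{Well-Posedness for Stochastic Delay Equations in Hilbert Spaces with Measurable Drift}
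\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle
\begin{abstract}
\textbf{Abstract}\\
We prove strong existence, pathwise uniqueness and stability, for every initial value, for stochastic evolution equations with a measurable drift, a Lipschitz delay term and non-degenerate multiplicative noise. In particular, the exceptional set of initial values in the theorem of Da Prato, Flandoli, Priola and R\"ockner is empty. For singular drifts, uniqueness holds among all solutions along which the drift is square integrable in time.
\end{abstract}

\section{Introduction and Main Results}
The subject of this paper is the stochastic delay equation
\begin{align}\label{deq}
\mathrm{d}X(t)=AX(t)\dd t+V(t,X_t)\dd t+b(t,X(t))\dd t+\sigma(t,X(t))\dd W(t)
\end{align}
in a Hilbert space. Here $A$ generates a semigroup, $W$ is a cylindrical Wiener process, $\sigma$ is Lipschitz and invertible, $V$ is a Lipschitz function of the segment
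$$X_t(s):=X(t+s),\quad s\in[-r,0],$$
and the drift $b$ is only measurable.

In $\R^d$ and without delay, well-posedness for bounded $b$ is the theorem of Zvonkin \cite{Zv} and Veretennikov \cite{Ve}. Krylov and R\"ockner \cite{KR} extended it to $b\in L^q(\R_{\geq0};L^p(\R^d))$ with $d/p+2/q<1$. Zhang \cite{Zh} admitted Sobolev diffusion coefficients, and Bachmann \cite{Ba}, whose paper is our starting point, added the delay term. Recent positive and negative results for critical drifts are in \cite{LZ}. The proofs in \cite{Zv,Ve,KR,Zh,Ba} rest on Sobolev estimates for a parabolic PDE, with constants that depend on $d$.

In infinite dimensions, Gy\"ongy and Pardoux \cite{GP} and Bally, Gy\"ongy and Pardoux \cite{BGP} treated the one-dimensional heat equation with a measurable drift that acts pointwise in space. For general drifts, uniqueness for every initial value is known under continuity assumptions. H\"older drifts were studied by Da Prato and Flandoli \cite{DF} and by Anzeletti, Butkovsky, Gerencs\'er and Shaposhnikov \cite{ABGS}. Dini drifts were studied by Wang \cite{Wa} and, with delay, by Huang and Wang \cite{HW}. Wresch \cite{Wr} treated measurable drifts whose coordinates decay very fast. For an arbitrary bounded measurable drift, the main result is due to Da Prato, Flandoli, Priola and R\"ockner \cite{DFPR1,DFPR2}. They assume additive noise and a self-adjoint $A$, and they obtain pathwise uniqueness for \emph{almost every} initial value with respect to the invariant Gaussian measure. As far as we know, it has remained open whether the exceptional set is needed, and there is no corresponding result for multiplicative noise. We settle both points.

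Our approach uses no PDE. The only smoothing property we need is that the transition probabilities of the driftless equation are Lipschitz in the starting point for the Hellinger distance. For two solutions $X$ and $Y$, we expand $\int (b(t,Y(t))-b(t,X(t)))\dd t$ over dyadic time scales, as in L\^e's stochastic sewing lemma \cite{Le}, with shifted conditioning times as in \cite{Ge}. At distance $2^{-n}$, about $2n$ scales contribute. Logarithmic losses of this kind, and their absorption by an Osgood-type argument, occur in \cite{Da,ABLM}. The key observation here is that the Hellinger bound controls each scale by a conditional variance of $b$, and that these variances have a finite sum because martingale increments are orthogonal. Passing from distance $2^{-n-1}$ to distance $2^{-n}$ uses up an amount of order $1/n$ of this sum. Since the harmonic series diverges, the solutions cannot separate.

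\begin{Notation}
Let $H\subset E$ be real separable Hilbert spaces with norms $\abs{\cdot}$ and $\abs{\cdot}_E$, where $\abs{y}_E\leq\abs{y}$ for $y\in H$. The solution takes values in $E$, while the noise and the drifts live on $H$. The basic case is $E=H$. For a fixed $r>0$, put $\Co:=C([-r,0],E)$ and $\Co_H:=C([-r,0],H)$, with supremum norms $\norm{\cdot}_\infty$ and $\norm{\cdot}_{H,\infty}$. The Hilbert--Schmidt norm of an operator from $H$ to $G$ is $\norm{\cdot}_{HS(H,G)}$. The Hellinger distance $h$ of two probability measures is given by
$$h(\mu,\nu)^2:=\int\big(\sqrt{\mathrm{d}\mu}-\sqrt{\mathrm{d}\nu}\big)^2.$$
\end{Notation}

The drift $b:\R_{\geq0}\times E\to H$ is always a Borel function. Our conditions on $A$ and $\sigma$ are of the type used by Peszat and Zabczyk \cite{PZ}.

\begin{Condition}\label{semic}
$A$ generates a $C_0$-semigroup $S$ on $E$, which restricts to a $C_0$-semigroup of contractions on $H$.
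\end{Condition}
\begin{Condition}\label{sigmac}
The map $\sigma:\R_{\geq0}\times E\to L(H)$ is strongly measurable, its values are invertible, and $\sigma$ and $\sigma^{-1}$ are bounded in operator norm.
\end{Condition}
\begin{Condition}\label{hsc}
There is a $\gamma\in[0,1/2)$ such that for every $T>0$ and some $C_T$,
$$\norm{S(t)\sigma(s,y)}_{HS(H,E)}\leq C_Tt^{-\gamma},\qquad
\norm{S(t)(\sigma(s,y)-\sigma(s,z))}_{HS(H,H)}\leq C_Tt^{-\gamma}\abs{y-z}_E$$
for all $s,t\in(0,T]$ and $y,z\in E$.
\end{Condition}
The next condition concerns the delay term, and the last one excludes explosion.
\begin{Condition}\label{lip}
$V:\R_{\geq0}\times\Co\to H$ is Borel. For every $R>0$ there is a $C_R$ such that, whenever $t,\norm{x}_\infty,\norm{y}_\infty\leq R$ and $x-y\in\Co_H$,
$$\abs{V(t,x)}\leq C_R,\qquad\abs{V(t,x)-V(t,y)}\leq C_R\norm{x-y}_{H,\infty}.$$
\end{Condition}
\begin{Condition}\label{growth}
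For some $C$, one has $\abs{b(t,y)}\leq C(1+\abs{y}_E)$ and $\abs{V(t,x)}\leq C(1+\norm{x}_\infty)$ for all $t,y,x$.
\end{Condition}

\begin{Definition}
Let $W$ be a cylindrical Wiener process on $H$ over a filtered probability space $(\Omega,\F,(\F_t),\Prob)$ with the usual conditions. Let $\tau$ be a bounded stopping time and $x\in\Co$. We write $X\in\mathcal S^\tau(x)$ if $X$ is a continuous adapted $E$-valued process with $X_0=x$ and $\int_0^\tau\abs{b(t,X(t))}\dd t<\infty$ such that, for $0\leq t\leq\tau$,
$$X(t)=S(t)x(0)+\int_0^tS(t-s)\big(V(s,X_s)+b(s,X(s))\big)\dd s+\int_0^tS(t-s)\sigma(s,X(s))\dd W(s).$$
The solution is \emph{strong} if it is adapted to the augmented filtration of $W$. It has \emph{finite energy} if
$$\int_0^\tau\abs{b(t,X(t))}^2\dd t<\infty\quad\text{almost surely.}$$
\end{Definition}

The main result is the following.

\begin{Theorem}\label{thm}
Assume \ref{semic}--\ref{growth}. For every $x\in\Co$, pathwise uniqueness holds for \eqref{deq} and there is a global strong solution $X^x$. If $x^j-x\to0$ in $\Co_H$, then for every $T>0$
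$$\sup_{0\leq t\leq T}\big|X^{x^j}(t)-X^x(t)\big|\to0\quad\text{in probability.}$$
\end{Theorem}

Uniqueness follows from a local version, in which $b$ may be singular.

\begin{Theorem}\label{locthm}
Assume \ref{semic}--\ref{lip} and let $x\in\Co$. Any two solutions $X,Y\in\mathcal S^\tau(x)$ of finite energy coincide on $[0,\tau]$. For $T>0$, every $X\in\mathcal S^T(x)$ of finite energy is strong. Such a solution exists if $V$ is bounded and
\begin{align}\label{kato}
\lim_{\delta\to0}\ \sup_{s\leq T,\,y\in E}\ \int_s^{s+\delta}\!\!\int_E\abs{b(t,z)}^2P_{s,t}(y,\mathrm{d}z)\dd t=0,
\end{align}
where $P_{s,t}$ are the transition probabilities of \eqref{deq} with $b=V=0$.
\end{Theorem}

In the setting of \cite{DFPR1,DFPR2}, this gives the following.

\begin{Corollary}\label{cor}
Let $A$ be self-adjoint and negative definite on $H$, with $(-A)^{-1+\delta}$ of trace class for some $\delta\in(0,1)$. Let $b:H\to H$ be Borel and bounded on bounded sets. Then pathwise uniqueness holds for
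$$\mathrm{d}X(t)=AX(t)\dd t+b(X(t))\dd t+\mathrm{d}W(t)$$
for every initial value in $H$. If $b$ has at most linear growth, there is a global strong solution.
\end{Corollary}

\begin{Remark}
Here are three further examples.
\begin{enumerate}
\item Let $E=H=L^2(0,1)$, let $A$ be the Dirichlet Laplacian, and let $\sigma(y)$ be multiplication by $\varsigma\circ y$, where $\varsigma:\R\to\R$ is Lipschitz, bounded and bounded away from zero. The heat kernel bound gives \ref{hsc} with $\gamma=1/4$. So the heat equation with multiplicative space-time white noise is well-posed for every bounded Borel map $b$ on $L^2(0,1)$, local or not.
\item If $\sigma=\operatorname{Id}$ and the embedding $H\subset E$ is Hilbert--Schmidt, then \ref{hsc} holds with $\gamma=0$, and $S$ need not be smoothing. On the $d$-dimensional torus one may take $H=L^2$, $E=H^{-m}$ with $m>d/2$, and $A=\Delta$, $A=i\Delta$ or $A=0$.
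\item For $E=H=\R^d$ and $A=0$, the drifts of \cite{KR,Zh,Ba} satisfy \eqref{kato} by Krylov's estimate \cite[Theorem 2.1]{Ba}.
\end{enumerate}
\end{Remark}

\begin{Remark}
The exponent $2$ in the definition of finite energy cannot be lowered. The equation $\mathrm{d}X=X^{-1}\1_{X\neq0}\dd t+\mathrm{d}W$ on $\R$ has a positive and a negative solution starting from $0$, both Bessel processes up to sign (cf.\ \cite{Ch}). Both satisfy $\int_0^1\abs{X}^{-q}\dd t<\infty$ for all $q<2$. By Tsirelson's example \cite{Ts}, $V$ cannot be merely bounded and measurable.

Our results do not contain all of \cite{Ba}: we assume a Lipschitz condition on $\sigma$, and we obtain no Lipschitz moment bound in the initial value. We also require $b$ to take values in the space $H$ on which the noise is non-degenerate.
\end{Remark}

\section{Existence}
Conditions \ref{semic}--\ref{lip} are assumed from now on. We fix $T\in\N$ and write $\E_s:=\E[\,\cdot\,|\F_s]$. Constants $C$ may depend on $T$ and on the constants in the conditions.

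\subsection{Hellinger Estimates for the Driftless Case}
We call a solution of
\begin{align}\label{free}
\mathrm{d}\Phi(t)=A\Phi(t)\dd t+\sigma(t,\Phi(t))\dd W(t)
\end{align}
a \emph{free solution}. The usual Lipschitz theory applies to \eqref{free}; see \cite[Chapters 7 and 9]{DZ}. For a bounded stopping time $s$ and an $\F_s$-measurable $\xi$, there is a unique continuous free solution $\Phi_{s,t}(\xi)$, $t\geq s$, starting from $\xi$. Free solutions are unique in law and strong Markov with respect to $(\F_t)$, with transition probabilities $P_{s,t}$.

\begin{Lemma}\label{Gronwall}
Let $0\leq s\leq t\leq T$ and let $\xi$ be $\F_s$-measurable. For $i=1,2$, let $R_i$ be an $H$-valued progressive process with bounded second moments, and let $Y_i$ be progressive with
$$Y_i(u)=S(u-s)\xi+R_i(u)+\int_s^uS(u-v)\sigma(v,Y_i(v))\dd W(v),\quad u\in[s,t].$$
Then for all $\Gamma\in\F_s$,
$$\E\1_\Gamma\abs{Y_1(t)-Y_2(t)}^2\leq C\sup_{s\leq u\leq t}\E\1_\Gamma\abs{R_1(u)-R_2(u)}^2.$$
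\end{Lemma}
\begin{proof}
By the first bound in \ref{hsc}, $\E\abs{Y_1(u)-Y_2(u)}_E^2$ is bounded in $u$. By the second bound, $Y_1(u)-Y_2(u)\in H$, and $\varphi(u):=\E\1_\Gamma\abs{Y_1(u)-Y_2(u)}^2$ is bounded and satisfies
$$\varphi(u)\leq2\E\1_\Gamma\abs{R_1(u)-R_2(u)}^2+C\int_s^u(u-v)^{-2\gamma}\varphi(v)\dd v.$$
Since $2\gamma<1$, Gronwall's lemma for weakly singular kernels applies.
\end{proof}

Bounds of the next kind are known as gradient estimates and log-Harnack inequalities; cf.\ \cite{PZ,WZ}. We include a proof, which is a discrete form of the argument behind Bismut's formula.

\begin{Lemma}\label{Hell}
There is a $C_0\geq1$ such that for $0\leq s<t\leq T$ and $y,z\in E$ with $y-z\in H$,
$$h\big(P_{s,t}(y,\cdot),P_{s,t}(z,\cdot)\big)\leq C_0\frac{\abs{y-z}}{\sqrt{t-s}}.$$
\end{Lemma}
\begin{proof}
Let $n\in\N$, $\eta:=(t-s)/n$, $t_j:=s+j\eta$ and $y_j:=y+\frac jn(z-y)$. By Lemma \ref{Gronwall},
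$$D_j:=\Phi_{s,t_j}(y_{j+1})-\Phi_{s,t_j}(y_j)\quad\text{satisfies}\quad\E\abs{D_j}^2\leq Cn^{-2}\abs{y-z}^2,\quad 0\leq j<n.$$
Put $Y_1(u):=\Phi_{s,u}(y_{j+1})$ for $u\in(t_j,t_{j+1}]$. Then $Y_1(t)=\Phi_{s,t}(z)$, and $Y_1$ solves the equation of Lemma \ref{Gronwall} with $\xi=y$ and
$$R_1(u)=\sum_{j:\,t_j<u}S(u-t_j)D_j.$$
Let $\tilde D_j:=D_j\1_{\abs{D_j}\leq M}$, with $M$ so large that $\sum_j\lVert D_j-\tilde D_j\rVert_{L^2}\leq1/n$. Define
$$a(u):=\eta^{-1}S(u-t_j)\tilde D_j\ \text{ for }u\in(t_j,t_{j+1}],\qquad R_2(u):=\int_s^uS(u-v)a(v)\dd v,$$
and let $Y_2$ be the solution belonging to $\xi=y$ and $R_2$. Each completed interval contributes $S(u-t_j)\tilde D_j$ to $R_2(u)$. Hence $\sup_u\norm{R_1(u)-R_2(u)}_{L^2}=O(1/n)$, and Lemma \ref{Gronwall} gives $Y_2(t)\to\Phi_{s,t}(z)$ in $L^2$ as $n\to\infty$.

The process $Y_2$ solves \eqref{free} with the additional bounded drift $a$. By Girsanov's theorem, the relative entropy of the law of $Y_2(t)$ with respect to $P_{s,t}(y,\cdot)$ is at most
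$$\frac12\E\int_s^t\abs{\sigma(u,Y_2(u))^{-1}a(u)}^2\dd u\leq C\eta^{-1}\sum_j\E\abs{D_j}^2\leq C\frac{\abs{y-z}^2}{t-s}.$$
Relative entropy is weakly lower semicontinuous and dominates $h^2$, so the claim follows.
\end{proof}

\subsection{Existence}
\begin{Theorem}\label{Existence}
Assume \ref{growth}, or assume that $V$ is bounded and \eqref{kato} holds. Then for every $x\in\Co$ there is, on some filtered probability space, a solution $X\in\mathcal S^T(x)$ of finite energy. Under \ref{growth}, every $X\in\mathcal S^\tau(x)$ with $\tau\leq T$ satisfies
\begin{align}\label{moment}
\E\sup_{t\leq\tau}\abs{X(t)}_E^2\leq C\big(1+\norm{x}_\infty^2\big).
\end{align}
\end{Theorem}
\begin{proof}
By \ref{hsc} and Lemma \ref{Conv}, the supremum of the $E$-norm of the stochastic convolution is bounded in $L^2$. So \eqref{moment} follows from Gronwall's lemma, applied pathwise.

Let $X$ be the free solution with $X_0=x$, and put
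\begin{align}\label{beta}
\beta(t):=\sigma(t,X(t))^{-1}\big(V(t,X_t)+b(t,X(t))\big).
\end{align}
In both cases $\int_0^T\abs{\beta}^2\dd t<\infty$ almost surely. Let $D$ be the stochastic exponential of $\int\langle\beta,\mathrm{d}W\rangle$. By Girsanov's theorem it suffices to show $\E D(T)=1$.

Under \ref{growth}, let $\tau_R$ be the first time at which $\abs{X}_E\geq R$. Under $D(T\wedge\tau_R)\Prob$, the process $X$ solves \eqref{deq} up to $T\wedge\tau_R$. By \eqref{moment},
$$\E D(T)\geq1-\E\big[D(T\wedge\tau_R)\1_{\tau_R\leq T}\big]\geq1-C(1+\norm{x}_\infty^2)R^{-2},$$
and we let $R\to\infty$. Under \eqref{kato}, Khas'minskii's lemma on short intervals and the Markov property show that $\int_0^T\abs{\beta}^2\dd t$ has all exponential moments. Then Novikov's criterion applies.
\end{proof}

\subsection{An Energy Estimate for the General Case}
The next lemma turns almost surely finite energy into finite expected energy. It is not needed if $b$ is bounded on bounded sets. Composing a forward and a backward conditional expectation, as we do in the proof, is a device of Rota \cite{Ro}.

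\begin{Lemma}\label{Exhaust}
Let $x\in\Co$ and $O(t):=\Phi_{0,t}(x(0))$. There are Borel sets $B_1\subset B_2\subset\dots\subset[0,T]\times E$ with the following properties.
\begin{enumerate}
\item $\E\int_0^T(\1_{B_m}\abs{b}^2)(t,O(t))\dd t<\infty$ for every $m$.
\item Let $X\in\mathcal S^\tau(x)$, $\tau\leq T$, have finite energy. Then almost surely, for every $u<\tau$, there is an $m$ such that $(t,X(t))\in B_m$ for almost all $t\in[0,u]$.
\end{enumerate}
\end{Lemma}
\begin{proof}
For rational $u\in(0,T]$ and $R\in\N$, let $\Gamma:=\{\int_0^u\abs{b(t,O(t))}^2\dd t\leq R\}$. By the Radon--Nikodym theorem, there is a Borel function $p=p_{u,R}$ on $[0,u]\times E$ with $p(t,O(t))=\Prob(\Gamma\,|\,O(t))$ for almost all $t$. It satisfies
\begin{align}\label{pR}
\E\int_0^u(p\abs{b}^2)(t,O(t))\dd t\leq R.
\end{align}
Let $\mathcal P_t$ and $\mathcal G_t$ be generated by $O$ on $[0,t]$ and on $[t,T]$, respectively. Put
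$$\xi:=\operatorname*{ess\,inf}_t\Prob(\Gamma\,|\,\mathcal P_t),\qquad\xi':=\operatorname*{ess\,inf}_t\E[\xi\,|\,\mathcal G_t].$$
Two applications of Lemma \ref{Positive} give $\xi'>0$ almost surely on $\Gamma$. By the Markov property, for almost all $t$,
$$p(t,O(t))=\E\big[\Prob(\Gamma\,|\,\mathcal P_t)\,\big|\,\mathcal G_t\big]\geq\xi'\quad\text{almost surely.}$$
Enumerate the pairs $(u,R)$, and let $B_m$ be the union of the sets $\{p_{u,R}\geq1/m\}$ over the first $m$ pairs. Then \eqref{pR} gives the first property.

For rational $u$, let $\mathcal N_u$ be the set of paths $y\in C([0,u],E)$ of finite energy for which no $B_m$ contains $(t,y(t))$ for almost all $t$. By Fubini's theorem and the above, $\mathcal N_u$ is a null set for the law of $O$. Now let $X$ be as in the second property. Define $\beta$ by \eqref{beta}, and let $\tau_R:=\tau\wedge\inf\{t:\int_0^t\abs{\beta}^2\dd s\geq R\}$. Under an equivalent measure, $X$ agrees with a free solution up to $\tau_R$. Hence $\Prob(X|_{[0,u]}\in\mathcal N_u,\ u<\tau_R)=0$. Since $\tau_R=\tau$ for large $R$, the second property follows.
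\end{proof}

\section{Pathwise Uniqueness}
Given two solutions, we will change the measure so that one of them becomes free. After localization, this leads to the following setting.

Let $R\geq1$, let $\tau\leq T$ be a stopping time, and set $b(t,\cdot):=0$ for $t>T$. Let $\beta,\theta$ be $H$-valued progressive processes that vanish after $\tau$. Let $X,Y$ be continuous adapted processes on $[-r,\infty)$ with deterministic initial segments. Put $Z:=Y-X$, and assume $Z_0\in\Co_H$ and the following.
\begin{enumerate}
\item[(H1)] $X$ solves \eqref{free}, and $Y$ solves \eqref{free} with the additional drift $g(t):=\sigma(t,Y(t))\theta(t)$.
\item[(H2)] $\int_0^T(\abs{\beta}^2+\abs{\theta}^2)\dd t\leq R$, and
$L(t):=\exp\big(-\int_0^t\langle\theta,\mathrm{d}W\rangle-\frac12\int_0^t\abs{\theta}^2\dd s\big)$ stays in $[1/R,R]$.
\item[(H3)] For almost all $t\leq\tau$,
$$g(t)=b(t,Y(t))-b(t,X(t))+\ell(t)+\big(\sigma(t,X(t))-\sigma(t,Y(t))\big)\beta(t),$$
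where $\abs{\ell(t)}\leq R\sup_{-r\leq s\leq t}\abs{Z(s)}$.
\item[(H4)] $\E\int_0^T\big(\abs{b(t,X(t))}^2+\abs{b(t,Y(t))}^2\big)\dd t\leq R$.
\end{enumerate}
By \ref{hsc} and Lemma \ref{Conv}, $Z$ is a continuous $H$-valued process. Put
$$\Theta(t):=1+\abs{b(t,X(t))}^2+\abs{b(t,Y(t))}^2+\abs{\beta(t)}^2+\abs{\theta(t)}^2,\qquad
\omega_n:=\E\sup_{0\leq s\leq T}\int_s^{s+2^{-n}}\Theta(t)\dd t.$$
Then $\omega_n\to0$ by dominated convergence.

\begin{Theorem}\label{Crossing}
There are $C$ and $n_0$, depending only on $T$, $R$ and the constants in \ref{sigmac} and \ref{hsc}, with the following property. If $n_0\leq n_1\leq n_2$ and $\norm{Z_0}_{H,\infty}\leq2^{-n_2-1}$, then
$$\Prob\Big(\sup_{0\leq t\leq\tau}\abs{Z(t)}>2^{-n_1}\Big)\sum_{n=n_1}^{n_2}\frac1n\leq C+C\sum_{n=n_1}^{n_2}\frac{\omega_n}{n}.$$
\end{Theorem}

The proof needs some preparation. By Girsanov's theorem, $Y$ is a free solution under $\Prob':=L(T)\Prob$. By (H2),
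\begin{align}\label{compare}
R^{-2}\,\E_s\xi\leq\E'_s\xi\leq R^2\,\E_s\xi\qquad\text{for all random variables }\xi\geq0.
\end{align}
Let $U$ be the unitary group of Theorem \ref{Dilation}, and put $f(t,y):=U(-t)b(t,y)$. Then $\abs{f}=\abs{b}$, and for $0\leq\alpha\leq t$,
\begin{align}\label{dilate}
\abs{\int_\alpha^tS(t-s)\big(b(s,Y(s))-b(s,X(s))\big)\dd s}\leq\abs{\int_\alpha^t\big(f(s,Y(s))-f(s,X(s))\big)\dd s}.
\end{align}

A \emph{block} of level $k\geq0$ is an interval $I=[j\delta_I,(j+1)\delta_I]\subset[0,T]$ with $\delta_I=2^{-k}$ and an integer $j\geq1$. We attach to it
$$s_I:=(j-1)\delta_I,\qquad s_I':=(j-\tfrac12)\delta_I,\qquad I^+:=[s_I,(j+1)\delta_I].$$
The halves $I_0,I_1$ of $I$ are blocks, and $I_i^+\subset I^+$. Define
\begin{align*}
w_I(s,y)&:=\int_I\int_E\abs{f(t,z)}^2P_{s,t}(y,\mathrm{d}z)\dd t,&&s\leq s_I',\\
u_I(s,y)&:=\int_I\int_Ef(t,z)P_{s,t}(y,\mathrm{d}z)\dd t,&&s\leq s_I',\\
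v_I(s,y)&:=\delta_I^{-1}\int_E\abs{u_I(s_I',z)-u_I(s,y)}^2P_{s,s_I'}(y,\mathrm{d}z),&&s\leq s_I,
\end{align*}
with $u_I:=0$ where $w_I=\infty$. By (H2) and (H4), $w_I$ is almost surely finite at all random points used below. At such points, $u_I(s,y)$ is the mean and $\delta_Iv_I(s,y)$ is the variance of $u_I(s_I',\cdot)$ under $P_{s,s_I'}(y,\cdot)$. For a stopping time $\vartheta\leq s_I'$, the strong Markov property gives
\begin{align}\label{mart}
u_I(\vartheta,X(\vartheta))=\E\Big[\int_If(t,X(t))\dd t\,\Big|\,\F_\vartheta\Big],
\end{align}
and the same holds for $Y$ under $\Prob'$. Finally, define the $\F_{s_I}$-measurable weights
$$m_I:=(v_I+v_{I_0}+v_{I_1})(s_I,X(s_I))+(v_I+v_{I_0}+v_{I_1})(s_I,Y(s_I)).$$

\begin{Lemma}\label{Bessel}
One has $\sum_I\E m_I\leq C$, where the sum runs over the blocks of all levels.
\end{Lemma}
\begin{proof}
Let $\lambda_t(s):=\E\abs{\E_{s\vee0}f(t,X(t))}^2$. This function is nondecreasing in $s$ and bounded by $\E\abs{f(t,X(t))}^2$. The function $v_I$ enters the sum at most twice: at $s=s_I$, and at $s=s_{\hat I}$ if $I$ is a half of a block $\hat I$. In both cases $[s,s_I']\subset[t-4\delta_I,t-\delta_I/2]$ for all $t\in I$. By \eqref{mart}, the Cauchy--Schwarz inequality and the orthogonality of martingale increments,
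$$\E v_I(s,X(s))\leq\int_I\big(\lambda_t(s_I')-\lambda_t(s)\big)\dd t\leq\int_I\big(\lambda_t(t-\delta_I/2)-\lambda_t(t-4\delta_I)\big)\dd t.$$
The sum over the levels telescopes. So the terms containing $X$ contribute at most $6\E\int_0^T\abs{f(t,X(t))}^2\dd t$. For the terms containing $Y$, argue in the same way under $\Prob'$ and use \eqref{compare}. Now apply (H4).
\end{proof}

\begin{proof}[Proof of Theorem \ref{Crossing}]
\emph{Step 1: reduction to one doubling of the distance.} Put
\begin{align*}
\rho_n&:=\tau\wedge\inf\{t\geq0:\abs{Z(t)}\geq2^{-n}\},\\
\Lambda_n&:=n\,\E\sum_{I:\ \rho_{n+1}\leq s_I<\rho_n}m_I+\E\int_{\rho_{n+1}}^{\rho_n+2^{-n}}\Theta(t)\dd t.
\end{align*}
We will show that
\begin{align}\label{goal}
\Prob(\rho_n<\tau)\leq C\Lambda_n,\qquad n_0\leq n\leq n_2.
\end{align}
This suffices. Indeed, the event in the theorem is contained in $\{\rho_n<\tau\}$ for $n_1\leq n\leq n_2$. The intervals $[\rho_{n+1},\rho_n)$ are disjoint, so Lemma \ref{Bessel}, (H2) and (H4) give $\sum_n\Lambda_n/n\leq C+\sum_n\omega_n/n$, with sums over $n_1\leq n\leq n_2$.

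\medskip
\emph{Step 2: stopping.} Fix $n$, and write $\eps:=2^{-n}$ and $\rho:=\rho_{n+1}$. Let $\delta=2^{-K}$ be the power of two with
$$8C_0^2\eps^2\leq\delta<16C_0^2\eps^2.$$
Choose $n_0\geq1$ such that $2\delta\leq\eps$ for $n\geq n_0$. Let $\mathcal D$ be the set of blocks of levels $0,\dots,K$. There are at most $2n$ such levels.

If $I\in\mathcal D$, $s\leq s_I$ and $\abs{y-z}\leq\eps$, then Lemma \ref{Hell} gives
$$h\big(P_{s,s_I'}(y,\cdot),P_{s,s_I'}(z,\cdot)\big)\leq C_0\eps(\delta_I/2)^{-1/2}\leq\tfrac12.$$
So by Lemma \ref{Variance}, provided $w_I$ is finite at both points,
\begin{align}\label{ulip}
\abs{u_I(s,y)-u_I(s,z)}^2\leq C\eps^2\big(v_I(s,y)+v_I(s,z)\big).
\end{align}

For blocks of level $K$, put $m_I':=w_I(s_I,X(s_I))+w_I(s_I,Y(s_I))$. For all other blocks, put $m_I':=0$. By \eqref{compare}, $m_I'\leq R^2\E_{s_I}\int_I\Theta\dd t$. Since $2\delta\leq2^{-n}$, it follows that
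\begin{align}\label{cost}
\E\sum_{I\in\mathcal D:\ \rho\leq s_I<\rho_n}(nm_I+m_I')\leq C\Lambda_n.
\end{align}
Let $c\in(0,1]$. It will be fixed in Step 4, and until then no constant depends on it. Define the stopping time
$$\rho':=\rho_n\wedge\inf\Big\{s\geq\rho:\sum_{I\in\mathcal D:\ \rho\leq s_I\leq s}(nm_I+m_I')>c\Big\}.$$
Call $I\in\mathcal D$ \emph{active} if $\rho\leq s_I<\rho'$. This event belongs to $\F_{s_I}$. By construction and by \eqref{cost},
\begin{align}\label{stop}
\sum_{I\text{ active}}(nm_I+m_I')\leq c,\qquad\sup_{-r\leq t\leq\rho'}\abs{Z(t)}\leq\eps,\qquad\Prob(\rho'<\rho_n)\leq C\Lambda_n/c.
\end{align}
Let $\hat Y$ equal $Y$ up to time $\rho'$, and put $\hat Y(t):=\Phi_{\rho',t}(Y(\rho'))$ afterwards. Then $\hat Y$ solves \eqref{free} with the drift $g\1_{[0,\rho']}$. It is a free solution under $L(\rho')\Prob$, and this measure also satisfies \eqref{compare}.

For a closed interval $J\subset[0,T]$, let $J_*:=J\cap[\rho,\rho']$ and
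$$G_J:=\sup_{t\in J_*}\abs{\int_{\min J_*}^tS(t-s)g(s)\dd s},$$
with $G_J:=0$ if $J_*$ is empty. These variables are bounded by (H2). Put $q_I:=\E_{s_I}G_{I^+}^2$.

\medskip
\emph{Step 3: estimates for one block.} For $I\in\mathcal D$, define
$$\varphi_I:=u_I\big(s_I\wedge\rho',Y(s_I\wedge\rho')\big)-u_I\big(s_I\wedge\rho',X(s_I\wedge\rho')\big)$$
and
$$\eta_I:=\begin{cases}
\varphi_{I_0}+\varphi_{I_1}-\varphi_I,&\text{if $I$ has level less than }K,\\
\int_I\big(f(t,\hat Y(t))-f(t,X(t))\big)\dd t-\varphi_I,&\text{if $I$ has level }K.
\end{cases}$$
Split $\eta_I=d_I+e_I$ with $e_I:=\E_{s_I}\eta_I$. By telescoping,
\begin{align}\label{tele}
\int_I\big(f(t,\hat Y(t))-f(t,X(t))\big)\dd t=\varphi_I+\sum_{I'\in\mathcal D,\ I'\subset I}(d_{I'}+e_{I'}).
\end{align}
On the event that $I$ is active, \eqref{ulip} gives
\begin{align}\label{phi}
\abs{\varphi_I}^2\leq C\eps^2m_I.
\end{align}
We claim that on the same event
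\begin{align}
\E_{s_I}\abs{d_I}^2&\leq C\eps^2m_I,&\abs{e_I}^2&\leq Cm_Iq_I&&\text{for levels less than }K,\label{coarse}\\
\E_{s_I}\abs{d_I}^2&\leq C\eps^2m_I',&\abs{e_I}^2&\leq C\eps^2m_I'\,\E_{s_I}\int_{(I^+)_*}\abs{\theta}^2\dd t&&\text{for level }K.\label{fine}
\end{align}

Let $I$ be active and of level less than $K$. Let $I'$ be one of its halves, and put $\vartheta:=s_{I'}\wedge\rho'\geq s_I$ and $F:=u_{I'}(s_{I'}',\cdot)$. By \eqref{ulip},
$$\abs{\varphi_{I'}}^2\leq C\eps^2\big(v_{I'}(\vartheta,X(\vartheta))+v_{I'}(\vartheta,Y(\vartheta))\big).$$
Now $\delta_{I'}v_{I'}(\vartheta,X(\vartheta))$ is the conditional variance of $F(X(s_{I'}'))$ given $\F_\vartheta$. By the law of total variance,
$$\E_{s_I}v_{I'}(\vartheta,X(\vartheta))\leq v_{I'}(s_I,X(s_I)).$$
The same holds for $Y$ under $\Prob'$, and hence under $\Prob$ with a factor $R^2$. Thus $\E_{s_I}\abs{\varphi_{I'}}^2\leq C\eps^2m_I$. Since $\varphi_I$ is $\F_{s_I}$-measurable, the first bound in \eqref{coarse} follows.

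For the second bound, note that $u_I(s_I,\cdot)=u_{I_0}(s_I,\cdot)+u_{I_1}(s_I,\cdot)$. By \eqref{mart}, the terms of $e_I$ that contain $X$ cancel. So $e_I$ is the sum over the two halves $I'$ of
$$\E_{s_I}u_{I'}(\vartheta,Y(\vartheta))-u_{I'}(s_I,Y(s_I))=\int F\dd\mu-\int F\dd\nu,$$
where
\begin{align*}
\mu&:=\E_{s_I}P_{s_{I'},s_{I'}'}\big(\hat Y(s_{I'}),\cdot\big),\\
\nu&:=\E_{s_I}P_{s_{I'},s_{I'}'}\big(\Phi_{s_I,s_{I'}}(Y(s_I)),\cdot\big)=P_{s_I,s_{I'}'}(Y(s_I),\cdot).
\end{align*}
Here we used that $\hat Y$ evolves freely between $\vartheta$ and $s_{I'}$. Since $S$ consists of contractions on $H$,
$$\abs{\int_{s_I}^tS(t-s)g(s)\1_{s\leq\rho'}\dd s}\leq G_{I^+},\qquad t\in I^+.$$
The joint convexity of $h^2$, Lemma \ref{Hell} and Lemma \ref{Gronwall} therefore give
$$h(\mu,\nu)^2\leq C\delta_I^{-1}\E_{s_I}\big|\hat Y(s_{I'})-\Phi_{s_I,s_{I'}}(Y(s_I))\big|^2\leq C\delta_I^{-1}q_I.$$
Moreover $\mu\leq R^2\nu$, by \eqref{compare} for $L(\rho')\Prob$. The first inequality of Lemma \ref{Variance}, with $a=\int F\dd\nu$, yields
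$$\abs{\int F\dd\mu-\int F\dd\nu}^2\leq(1+R)^2h(\mu,\nu)^2\,\delta_{I'}v_{I'}(s_I,Y(s_I))\leq Cq_Im_I.$$
This proves \eqref{coarse}.

Now let $I$ be active and of level $K$, and put $\xi:=\int_If(t,\hat Y(t))\dd t$. Then $\E_{s_I}\abs{\xi}^2\leq R^2\delta m_I'\leq C\eps^2m_I'$, and the same bound holds with $X$ in place of $\hat Y$. This gives the first bound in \eqref{fine}. With $D:=L(\rho'\wedge\max I)/L(s_I)$, Bayes' formula gives
$$e_I=\E_{s_I}\xi-u_I(s_I,Y(s_I))=\E_{s_I}[(1-D)\xi].$$
By It\^o's isometry and (H2), $\E_{s_I}(1-D)^2\leq R^4\E_{s_I}\int_{(I^+)_*}\abs{\theta}^2\dd t$. The second bound in \eqref{fine} follows from the Cauchy--Schwarz inequality.

\medskip
\emph{Step 4: summation over the blocks.} Let $J\subset[0,T]$ be a deterministic closed interval. Write $\sum^J$ for the sum over the active blocks $I$ with $I^+\subset J$. We claim that
\begin{align}\label{sew}
\E G_J^2\leq C\eps^2\,\E\Big[\sum\nolimits^J(nm_I+m_I')+\int_{J_*}\Theta\dd t\Big]+\frac{Cc}{n}\,\E\sum\nolimits^Jq_I.
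\end{align}
Let $\alpha:=\min J_*$ and $t\in J_*$, and insert (H3) into $\int_\alpha^tS(t-s)g(s)\dd s$. By \eqref{stop} and \ref{hsc}, the terms containing $\ell$ and $\beta$ contribute at most
$$C\eps\int_\alpha^t\big(1+(t-s)^{-\gamma}\abs{\beta(s)}\big)\dd s\leq C\eps\Big(\int_{J_*}\Theta\dd s\Big)^{1/2}.$$
It remains to bound the right-hand side of \eqref{dilate}.

Let $\mathcal I:=\{I\in\mathcal D:I^+\subset[\alpha,t]\}$. These are exactly the active blocks with $I^+\subset J$ and $\max I\leq t$. If a block belongs to $\mathcal I$, so do all its sub-blocks in $\mathcal D$. A maximal block of $\mathcal I$ of level $k\geq1$ lies within distance $4\cdot2^{-k}$ of $\alpha$ or of $t$. So each level contains at most $C$ maximal blocks. The maximal blocks do not overlap, and they cover $[\alpha,t]$ up to a set of measure at most $3\delta\leq C\eps^2$. The integral over this set is again at most $C\eps(\int_{J_*}\Theta\dd s)^{1/2}$. On the maximal blocks we have $\hat Y=Y$, so by \eqref{tele} the rest of the integral equals
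$$\sum_{I\in\mathcal I\text{ maximal}}\varphi_I+\sum_{I\in\mathcal I}d_I+\sum_{I\in\mathcal I}e_I.$$
We bound these three sums uniformly in $t$.

The first sum has at most $Cn$ terms. By \eqref{phi}, its squared norm is at most $Cn\eps^2\sum^Jm_I$.

For the second sum, order the blocks of level $k$ with $I^+\subset J$ in time. Let $M_k$ be the largest norm of a partial sum of the corresponding variables $\1_{\{I\text{ active}\}}d_I$. Each of these variables is $\F_{\max I}$-measurable and centred given $\F_{s_I}$. Taking every second block therefore gives a martingale difference sequence. Moreover,
$$\Big|\sum_{I\in\mathcal I}d_I\Big|^2\leq4n\sum_{k<K}M_k^2+2M_K^2.$$
By Doob's inequality, \eqref{coarse} and \eqref{fine}, the expectation of the right-hand side is at most $C\eps^2\E\sum^J(nm_I+m_I')$.

For the third sum, \eqref{coarse}, \eqref{fine}, the Cauchy--Schwarz inequality and \eqref{stop} give
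$$\Big(\sum\nolimits^J\abs{e_I}\Big)^2\leq\frac{Cc}n\sum\nolimits^Jq_I+C\eps^2\sum\nolimits^J\1_{\{\delta_I=\delta\}}\E_{s_I}\int_{(I^+)_*}\abs{\theta}^2\dd s.$$
The last term has expectation at most $C\eps^2\E\int_{J_*}\Theta\dd s$. This proves \eqref{sew}.

Let $Q:=\E\sum_{I\text{ active}}q_I$. It is finite, and $Q\leq\sum_{I\in\mathcal D}\E G_{I^+}^2$. We sum \eqref{sew} over $J=I^+$, $I\in\mathcal D$. The intervals $I^+$ of one level cover almost every point at most twice, and there are at most $2n$ levels. With \eqref{cost} we obtain
$$Q\leq Cn\eps^2\Lambda_n+C_1cQ$$
for a constant $C_1\geq1$ that does not depend on $c$. Fix $c:=1/(2C_1)$. Then $Q\leq Cn\eps^2\Lambda_n$, and \eqref{sew} for $J=[0,T]$ gives
\begin{align}\label{Gbound}
\E G_{[0,T]}^2\leq C\eps^2\Lambda_n.
\end{align}

\emph{Step 5: conclusion.} Let
$$N(t):=\int_0^tS(t-s)\1_{(\rho,\rho_n]}(s)\big(\sigma(s,Y(s))-\sigma(s,X(s))\big)\dd W(s).$$
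By \ref{hsc} and Lemma \ref{Conv},
\begin{align}\label{Nbound}
\E\sup_{t\leq T}\abs{N(t)}^p\leq C\eps^p\,\E(\rho_n-\rho)\leq C\eps^p\Lambda_n.
\end{align}
On $\{\rho_n<\tau\}$ we have $\abs{Z(\rho_n)}=\eps$ and $\abs{Z(\rho)}=\eps/2$. If also $\rho'=\rho_n$, then
$$\frac\eps2\leq\abs{Z(\rho_n)-S(\rho_n-\rho)Z(\rho)}\leq G_{[0,T]}+\abs{N(\rho_n)}.$$
So \eqref{goal} follows from \eqref{stop}, \eqref{Gbound}, \eqref{Nbound} and Markov's inequality.
\end{proof}

\begin{Remark}
The variances in \eqref{ulip} matter even for bounded $b$. With $\sup\abs b$ in their place, every level would carry the full weight, and Lemma \ref{Bessel} would lose a factor $n$. The argument would then produce the convergent series $\sum n^{-2}$ in place of $\sum n^{-1}$, and uniqueness would not follow.
\end{Remark}

\begin{proof}[Proof of Theorem \ref{locthm}]
Let $X,Y\in\mathcal S^\tau(x)$ have finite energy, and choose $T\geq\tau$. On $[0,\tau]$, define $\beta$ by \eqref{beta}, and put
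\begin{align*}
\theta(t)&:=\sigma(t,Y(t))^{-1}\big(V(t,Y_t)+b(t,Y(t))\big)-\beta(t),\\
L(t)&:=\exp\Big(-\int_0^t\langle\theta,\mathrm{d}W+\beta\dd s\rangle-\frac12\int_0^t\abs{\theta}^2\dd s\Big).
\end{align*}
Both $\beta$ and $\theta$ are almost surely square integrable in time, so $L$ is continuous and positive. Take the sets $B_m$ of Lemma \ref{Exhaust}. For $m\geq2$, let $\tau_m$ be the minimum of $\tau$ and the infimum of the times $t$ at which one of the following holds:
\begin{gather*}
\abs{X(t)}_E+\abs{Y(t)}_E\geq m,\qquad\int_0^t(\abs{\beta}^2+\abs{\theta}^2)\dd s\geq m,\qquad L(t)\notin(1/m,m),\\
\int_0^t\big(\1_{B_m^c}(s,X(s))+\1_{B_m^c}(s,Y(s))\big)\dd s>0.
\end{gather*}
By Lemma \ref{Exhaust}, $\tau_m\uparrow\tau$ almost surely.

Fix $m$. By Girsanov's theorem, $\tilde W:=W+\int_0^{\cdot\wedge\tau_m}\beta\dd s$ is a cylindrical Wiener process under an equivalent measure $\Q$. After $\tau_m$, replace $X$ and $Y$ by their continuations as free solutions driven by $\tilde W$, and replace $\beta$ and $\theta$ by zero. We check (H1)--(H4) for $\Q$, $\tilde W$, the stopping time $\tau_m$, the drift $\1_{B_m}b$ and a sufficiently large $R$.

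(H1) and (H2) hold by construction. Since $\sigma(t,X(t))\beta(t)=V(t,X_t)+b(t,X(t))$ for $t\leq\tau_m$, (H3) holds with $\ell(t)=V(t,Y_t)-V(t,X_t)$, by \ref{lip}. For $X$, (H4) is the first property in Lemma \ref{Exhaust}. For $Y$, it follows from that property and \eqref{compare}.

We have $Z_0=0$ and $\omega_n\to0$. Divide the inequality of Theorem \ref{Crossing} by $\sum_{n=n_1}^{n_2}1/n$ and let $n_2\to\infty$. This gives
$$\Q\Big(\sup_{t\leq\tau_m}\abs{Z(t)}>2^{-n_1}\Big)=0\qquad\text{for all }n_1\geq n_0.$$
Hence $X=Y$ on $[0,\tau_m]$ for all $m$, and by continuity on $[0,\tau]$.

Now let $X\in\mathcal S^T(x)$ have finite energy. We use the argument of Yamada and Watanabe; see \cite{Ku} for a general form. Two copies of $X$ that are conditionally independent given $W$ are solutions on a common filtered space, and both have finite energy. So they coincide, and $X$ is an adapted functional of $W$. The existence statement now follows from Theorem \ref{Existence}.
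\end{proof}

\begin{proof}[Proof of Theorem \ref{thm}]
Under \ref{growth}, every solution has finite energy. Theorems \ref{Existence} and \ref{locthm} give a unique strong solution on each interval $[0,T]$, and hence a global one.

For the stability statement, let $X:=X^x$ and $Y:=X^{x^j}$, and define $\beta,\theta,L$ as in the previous proof. Fix $\eta>0$. By \eqref{moment}, there is an $m$ such that, for all $j$, the process $\abs{X}_E+\abs{Y}_E$ reaches $m$ on $[0,T]$ with probability at most $\eta$. Until then, $\beta$ and $\theta$ are bounded uniformly in $j$. Let $\tau^j$ be the minimum of $T$, this hitting time, and the exit time of $L$ from $(1/m',m')$. For large $m'$ we have $\Prob(\tau^j<T)\leq2\eta$ for all $j$.

Define $\Q^j$ and the free continuations after $\tau^j$ as before. Then (H1)--(H4) hold for the bounded drift $\1_{\{\abs{y}_E\leq m\}}b$, and $\omega_n\leq C2^{-n}$, where $R$ and $C$ do not depend on $j$. As $j\to\infty$, we may let $n_2\to\infty$ in Theorem \ref{Crossing}. Thus
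$$\Q^j\Big(\sup_{0\leq t\leq\tau^j}\abs{Y(t)-X(t)}>2^{-n_1}\Big)\to0\qquad\text{for all }n_1\geq n_0.$$
The densities $\mathrm{d}\Prob/\mathrm{d}\Q^j$ are bounded in $L^2(\Q^j)$, uniformly in $j$. So the same convergence holds under $\Prob$. Since $\eta$ was arbitrary, the claim follows.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
Take $E=H$, $V=0$ and $\sigma=\operatorname{Id}$. If $\lambda_k$ are the eigenvalues of $-A$, then
$$\norm{S(t)}_{HS(H,H)}^2=\sum_ke^{-2\lambda_kt}\leq Ct^{-1+\delta}\sum_k\lambda_k^{-1+\delta}.$$
So \ref{hsc} holds with $\gamma=(1-\delta)/2$. Solutions have continuous paths and therefore finite energy. Now apply Theorems \ref{locthm} and \ref{thm}.
\end{proof}

\appendix
\section{Appendices}
\begin{Theorem}[Sz.-Nagy]\label{Dilation}
Let $S$ be a $C_0$-semigroup of contractions on $H$. There are a separable Hilbert space $\hat H\supset H$ and a strongly continuous unitary group $U$ on $\hat H$ with $S(t)y=\pi U(t)y$ for $t\geq0$ and $y\in H$. Here $\pi$ is the orthogonal projection onto $H$.
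\end{Theorem}
\begin{proof}
See \cite[Chapter I]{SF}; for a real space, complexify first. The use of this theorem for maximal inequalities is due to Hausenblas and Seidler \cite{HS}.
\end{proof}

\begin{Lemma}\label{Conv}
Let $G\in\{H,E\}$, and let $\Psi$ be a strongly progressive $L(H)$-valued process with $\norm{S(t)\Psi(s)}_{HS(H,G)}\leq\eps t^{-\gamma}$ for $s,t\in(0,T]$. Then $N_\Psi(t):=\int_0^tS(t-s)\Psi(s)\dd W(s)$ has a continuous $G$-valued version. There is a $p=p(\gamma)\geq2$ such that for stopping times $\rho\leq\rho'\leq T$ and $\Psi':=\1_{(\rho,\rho']}\Psi$,
$$N_{\Psi'}(\rho')=N_\Psi(\rho')-S(\rho'-\rho)N_\Psi(\rho),\qquad\E\sup_{t\leq T}\abs{N_{\Psi'}(t)}_G^p\leq C\eps^p\,\E(\rho'-\rho).$$
By localization, the continuity and the identity remain valid if $\eps$ is replaced by a continuous adapted process $\eps(s)$.
\end{Lemma}
\begin{proof}
Let $a:=(1-2\gamma)/4$ and $p>1/a$. The factorization method \cite[Chapters 5 and 7]{DZ} gives continuity and the bound
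$$\E\sup_{t\leq T}\abs{N_{\Psi'}(t)}_G^p\leq C\int_0^T\E\Big(\int_0^t(t-s)^{-2a}\norm{S(t-s)\Psi'(s)}_{HS(H,G)}^2\dd s\Big)^{p/2}\dd t.$$
The inner integral is at most $C\eps^2(\rho'-\rho)^{2a}$, and $ap>1$. The identity is the standard one for stopped convolutions; see the appendix of \cite{BMS}.
\end{proof}

\begin{Lemma}\label{Variance}
Let $\mu,\nu$ be probability measures, and let $F\in L^2(\mu+\nu)$ take values in a Hilbert space. Put $\Delta:=\abs{\int F\dd\mu-\int F\dd\nu}$. For every vector $a$,
$$\Delta\leq h(\mu,\nu)\big(\norm{F-a}_{L^2(\mu)}+\norm{F-a}_{L^2(\nu)}\big).$$
If $h(\mu,\nu)\leq1/2$, then $\Delta\leq2h(\mu,\nu)\big(\sqrt{\operatorname{Var}_\mu F}+\sqrt{\operatorname{Var}_\nu F}\big)$.
\end{Lemma}
\begin{proof}
Apply the Cauchy--Schwarz inequality to $\int(F-a)(\sqrt{\mathrm{d}\mu}+\sqrt{\mathrm{d}\nu})(\sqrt{\mathrm{d}\mu}-\sqrt{\mathrm{d}\nu})$. For the second claim, take $a=\int F\dd\mu$ and use $\norm{F-a}_{L^2(\nu)}\leq\sqrt{\operatorname{Var}_\nu F}+\Delta$.
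\end{proof}

\begin{Lemma}\label{Positive}
Let $\xi\geq0$ be bounded, and let $(\mathcal A_t)$ be a family of $\sigma$-fields that is totally ordered by inclusion. Then $\operatorname*{ess\,inf}_t\E[\xi\,|\,\mathcal A_t]>0$ almost surely on $\{\xi>0\}$.
\end{Lemma}
\begin{proof}
Take finitely many of the $\sigma$-fields in increasing order, and let $\lambda>0$. Decomposing according to the first index at which the conditional expectation is below $\lambda$ gives
$$\E\big[\xi\,\1_{\{\min_i\E[\xi|\mathcal A_{t_i}]<\lambda\}}\big]\leq\lambda.$$
The essential infimum is attained along a countable subfamily, so it satisfies the same bound. Let $\lambda\to0$.
\end{proof}

\end{document}
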